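# Random walk on the incipient infinite cluster of the Gaussian free field in six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal G$ be the incipient infinite cluster (IIC) for the critical level set of the Gaussian free field on the cable graph of $\mathbb Z^d$. We prove the Alexander–Orbach conjecture for $\mathcal G$ at the upper critical dimension $d=6$: the simple random walk has spectral dimension $4/3$. The proof covers all $d\ge 6$. It also gives the almost sure growth of volume, resistance and displacement up to subpolynomial factors.

**MSC.** Primary 60K37; Secondary 60K35, 60G60, 60J35.

**Keywords.** Gaussian free field, incipient infinite cluster, random walk, cut times, heat kernel.

## 1. Introduction

Let $d\ge3$, let $g$ be the Green function of simple random walk on $\mathbb Z^d$, and let $\varphi$ be the centred Gaussian field with covariance $g$. Replace each edge by an interval, called a cable, and extend $\varphi$ to the cables by Brownian bridges. An edge is *open* if $\varphi$ has no zero on its cable. Equivalently, given $\varphi$ on $\mathbb Z^d$, the edges $\{x,y\}$ are open independently with probabilities $1-\exp(-(\varphi_x\varphi_y)_+/d)$. Write $\mathcal C(x)$ for the open cluster of $x$, and $\mathcal C=\mathcal C(0)$. Lupu [Lu] showed that this model is critical, and that its clusters are those of a Brownian loop soup. Its upper critical dimension is $6$; see [We1], [CD1], [CD2].

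Let $\mathbb P_{\rm IIC}$ be any weak limit point of $\mathbb P(\,\cdot\mid 0\leftrightarrow x)$ as $|x|\to\infty$. The IIC $\mathcal G$ is the cluster of $0$ under this law. The limit in fact exists, by [CD3] for $d\ne6$ and by [We2] for all $d\ge 3$. Let $Y$ be the continuous time simple random walk on $\mathcal G$, with law $P^0$ and transition density $q_t(x,y)$ (see Section 4). The spectral dimension is
$$d_s(\mathcal G)=-2\lim_{t\to\infty}\frac{\log q_t(0,0)}{\log t}.$$

Alexander and Orbach [AO] predicted the value $4/3$ for critical percolation, and this is now expected to hold at and above the upper critical dimension. On trees, following Kesten [Ke], it was proved by Barlow and Kumagai [BK]. Their idea was to read off the heat kernel from the volume and resistance of sets around the root, once these sets are known to be good at all large scales. The method was carried to oriented percolation in [BJKS], and to high dimensional Bernoulli percolation by Kozma and Nachmias [KN].

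For the free field, Ganguly and Nam [GN] proved the conjecture for $d>20$, and Ganguly and Jing [GJ] obtained sharp estimates on the chemical distance for $d>6$. In $d=6$ the one-arm exponent is known [CD2] (see also [Ga]), but to our knowledge the exponents for the resistance and the random walk were open. At an upper critical dimension, the closest result we know is that of Halberstam and Hutchcroft [HH] for the uniform spanning tree of $\mathbb Z^4$, which has no cycles.

Cycles are the difficulty here. Up to absolute continuity, $\mathcal G$ consists of a random walk path $X$ together with the clusters of an independent field that touch it [We2]. One expects the first $n$ steps to carry volume about $n^2$ and resistance about $n$, which gives the time scale $n^3$ and $d_s=4/3$. But a cluster joins $X_s$ to $X_t$ with probability of order $|t-s|^{1-d/2}$, and the sum of this over $s<0<t$ is finite only for $d>6$. When $d=6$, every dyadic scale contributes a constant. A first moment bound therefore cannot exclude short cuts which reduce the resistance by a power of $n$.

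Put
$$h(t)=\exp\big((\log\log t)^3\big),$$
so that $h(t)=t^{o(1)}$. We write $f_1(r)\approx f_2(r)$ if $h(r)^{-c}\le f_1(r)/f_2(r)\le h(r)^c$ for all large $r$, with $c=c(d)$. The meaning of "large" may be random.

**Theorem 1.1.** *Let $d\ge6$.*

*(a) $\mathbb P_{\rm IIC}$-a.s., for all large $t$,*
$$t^{-2/3}h(t)^{-c}\le q_t(0,0)\le c\,t^{-2/3}(\log t)^6 .$$

*(b) $d_s(\mathcal G)=4/3$, $\mathbb P_{\rm IIC}$-a.s.*

Let $d_{\mathcal G}$ be the graph distance on $\mathcal G$, and $B(0,r)$ the corresponding ball. Let $|x|$ be the sup norm and $\Lambda(r)=\{x\in\mathbb Z^d:|x|\le r\}$. Write $\tau_B$ for the exit time of $Y$ from $B$, and $R_{\rm eff}$ for effective resistance in $\mathcal G$.

**Theorem 1.2.** *Let $d\ge 6$. For $\mathbb P_{\rm IIC}$-a.e. $\mathcal G$ we have $E^0\tau_{B(0,r)}\approx r^3$ and $E^0\tau_{\Lambda(r)}\approx r^6$. Further, $P^0$-a.s.,*
$$\sup_{s\le t}d_{\mathcal G}(0,Y_s)\approx t^{1/3},\qquad \sup_{s\le t}|Y_s|\approx t^{1/6}.$$

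Both results follow from the geometry of $\mathcal G$.

**Theorem 1.3.** *Let $d\ge6$. Then $\mathbb P_{\rm IIC}$-a.s.,*
$$|B(0,r)|\approx r^2,\qquad R_{\rm eff}(0,B(0,r)^c)\approx r,$$
$$|\mathcal G\cap\Lambda(r)|\approx r^4,\qquad R_{\rm eff}(0,\Lambda(r)^c)\approx d_{\mathcal G}(0,\Lambda(r)^c)\approx r^2 .$$

We expect the true corrections in $d=6$ to be powers of the logarithm. We do not identify them.

The main step is to count cut times of $X$, that is, times which no cluster bridges. A capacity estimate shows that the probability $\rho(m)$ of a cut time up to scale $m$ is at least $c/\log m$. Since $\rho$ is decreasing, it is then almost constant over most long ranges of scales. Over such a range, nearly all local cut times are global ones, and the number of local cut times is concentrated. The model for this argument is Lawler's treatment of random walk intersections in $\mathbb Z^4$ [La], which was applied to the resistance of the trace in [Sh].

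In Section 2 we construct $\mathcal G$ and estimate its volume. Section 3 deals with cut times. Section 4 contains the random walk estimates for a deterministic graph, and in Section 5 we prove the theorems.

From now on $d\ge6$. The constants $c,c',c_i$ are positive and depend only on $d$, and $c,c'$ may change between lines.

## 2. The incipient infinite cluster

For $S\subset\mathbb Z^d$ let $S^+$ be $S$ together with its neighbours. Write $g(x)=g(0,x)$, and $g_\Lambda$ for the Green function killed outside $\Lambda$. We use the following standard estimates [La]: $g(x)\asymp(1+|x|)^{2-d}$, $g(y,x)/g(x)\to1$ as $|x|\to\infty$, and, for $r\ge2$,
$$\sup_u\sum_{x\in\Lambda(r)}g(u,x)\le cr^2,\qquad (g*g)(x)\le c(1+|x|)^{4-d},\qquad \sum_{x\in\Lambda(r)}g(x)\,(g*g)(x)\le c\log r .\tag{2.1}$$
The capacity of a finite set $S$ is the sum over $S$ of the probabilities of never returning to $S$. It is increasing in $S$, and
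$$\operatorname{cap}(S)\ge |S|^2/\mathcal I(S),\qquad\text{where }\ \mathcal I(S)=\sum_{y,z\in S}g(y,z).\tag{2.2}$$

We need three facts about the field.

**(F1)** ([Lu].) The field $L=\varphi^2/2$ is the occupation field of a Poisson process of Brownian loops on the cable graph. Given $L$, the signs of $\varphi$ on the components of $O=\{L>0\}$ are independent and symmetric. For a box $\Lambda$, let $\tilde\Lambda$ consist of $\Lambda$ and the interiors of the cables with an endpoint in $\Lambda$. The loops inside $\tilde\Lambda$ have occupation field $L_\Lambda=(\varphi^\Lambda)^2/2$, where $\varphi^\Lambda$ is the free field with zero boundary values. Hence $O_\Lambda=\{L_\Lambda>0\}$ increases with $\Lambda$, and boxes at distance at least $2$ carry independent fields.

**(F2)** ([Lu], [LJ].) For $u,v\in\Lambda$,
$$\mathbb P(u\leftrightarrow v\text{ in }O_\Lambda)=\frac2\pi\arcsin\frac{g_\Lambda(u,v)}{\sqrt{g_\Lambda(u,u)g_\Lambda(v,v)}} .$$
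This holds also for $\Lambda=\mathbb Z^d$, so $\mathbb P(u\leftrightarrow v)\asymp g(u,v)$. The probability that every loop through $u$ stays in $\tilde\Lambda$ is $(g_\Lambda(u,u)/g(u,u))^{1/2}$.

**(F3)** ([DPR1].) For $T>1/g(0)$, the cable cluster of $0$ in $\{\varphi\ge0\}$ has capacity greater than $T$ with probability $\pi^{-1}\arctan\big((g(0)T-1)^{-1/2}\big)$. In particular $\mathcal C$ is a.s. finite, and $\mathbb P(\operatorname{cap}(\mathcal C)>T)\le cT^{-1/2}$.

If $\Lambda=\Lambda(r/2)$ and $u\in\Lambda(r/3)$, then $g(u,v)-g_\Lambda(u,v)\le cr^{-4}$ for all $v$, by the strong Markov property at the exit from $\Lambda$. Also $\sup_{v\ne u}g(u,v)/g(0)<1$. So (F2) gives
$$\mathbb P(u\leftrightarrow v\text{ in }O\text{ but not in }O_\Lambda)\le cr^{-4},\qquad \mathbb P(\text{a loop through $u$ leaves }\tilde\Lambda)\le cr^{-4}.\tag{2.3}$$

**Notation.** Take a Brownian motion on the cable graph, started at $0$ and independent of the loops. The successive distinct lattice points that it visits form a simple random walk $(X_i)$. During its $i$-th stay it gains local time $\xi_i$ at $X_i$, and it makes excursions from $X_i$ which reach no neighbour. Let $X_i+D_i$ be the set on which the local time of these excursions is positive. By excursion theory the pairs $(\xi_i,D_i)$ are i.i.d. and independent of $X$, and $\xi_i$ is exponential with mean $1$. We extend $(X_i,\xi_i,D_i)$ to all $i\in\mathbb Z$, keeping $X_0=0$.

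Let $X[a,b]=\{X_a,\dots,X_b\}$. Let $W[a,b]$ be the union of the sets $X_i+D_i$, $a\le i\le b$, and the cables $[X_i,X_{i+1}]$, $a\le i<b$. Write $\omega$ for the set of edges whose cables lie in $O$, and $\omega[a,b]$ for those whose cables lie in $O\cup W[a,b]$. Let $K[a,b]$ be the cluster of $X_a$ in $\omega[a,b]$, and $K_n=K[0,n]$. A superscript $\Lambda$ means that $O$ is replaced by $O_\Lambda$.

Every edge of $\omega[a,b]\setminus\omega$ is incident with $X[a,b]$. Hence
$$K[a,b]=\bigcup_{u\in U[a,b]}\mathcal C(u),\tag{2.4}$$
where $U[a,b]\subset X[a,b]^+$ consists of $X[a,b]$ and its neighbours in $\omega[a,b]$.

**Lemma 2.1.** *Let $F\ge0$ be a function of the edge configuration.*

*(a) Let $\Lambda\ni0$ be a box or $\mathbb Z^d$, and let $\sigma_\Lambda$ be the exit time of $X$ from $\Lambda$. Then*
$$\mathbb E\big[|\varphi^\Lambda_0\varphi^\Lambda_x|\,F(\omega^\Lambda);\,0\leftrightarrow x\text{ in }O_\Lambda\big]=\sum_{k\ge0}\mathbb E\big[F(\omega^\Lambda[0,k]);\,X_k=x,\ k<\sigma_\Lambda\big].$$

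*(b) For $x\ne0$,*
$$\mathbb E[F(\omega);\,0\leftrightarrow x]\le\sum_{k\ge1}\mathbb E\big[(\xi_0\xi_k)^{-1/2}F(\omega[0,k]);\,X_k=x\big].$$

*Proof.* Let $\ell_s$ be the local time field of the Brownian motion killed on leaving $\tilde\Lambda$. Dynkin's isomorphism theorem (see [MR, Chapter 8]) states that
$$\mathbb E\big[\varphi_0^\Lambda\varphi_x^\Lambda H(L_\Lambda)\big]=\mathbb E\int_0^\infty H(L_\Lambda+\ell_s)\,d\ell_s(x).$$
By (F1), on the left we may replace $\varphi_0^\Lambda\varphi^\Lambda_x$ by $|\varphi_0^\Lambda\varphi^\Lambda_x|1_{\{0\leftrightarrow x\text{ in }O_\Lambda\}}$. The resulting identity extends to all $H\ge0$.

On the right, split the integral according to the stay $k$. The time $\xi_k$ is exponential with mean $1$, and is independent of the Poisson process of excursions which reach no neighbour. So integrating over $[0,\xi_k]$ has the same mean as evaluating at $\xi_k$. At that moment the set where $L_\Lambda+\ell$ is positive is $O_\Lambda\cup W[0,k]$. This gives (a).

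For (b), take $H(L)=F(\omega)/(2\sqrt{L(0)L(x)})$, and use $\ell(0)\ge\xi_0$ and $\ell(x)\ge\xi_k$. $\square$

Note that $\mathbb E(\xi_0\xi_k)^{-3/4}<\infty$ for $k\ge1$. The next result is contained in Werner's finer description of the IIC [We2]; we include the short proof.

**Proposition 2.2.** *$\mathbb P_{\rm IIC}$ is absolutely continuous with respect to the law of $\omega[0,\infty)$.*

*Proof.* Let $A$ depend on the edges with both endpoints in a finite set $S$. Lemma 2.1(b) and Hölder's inequality give $\mathbb P(\omega\in A\mid 0\leftrightarrow x)\le c\,p_x^{1/3}$, where
$$p_x=g(x)^{-1}\sum_k\mathbb P(X_k=x,\ \omega[0,k]\in A).$$
Let $\sigma=\sigma_{\Lambda(r)}$, with $S\subset\Lambda(r/2)$. Replacing $\omega[0,k]$ by $\omega[0,\sigma]$ has an effect only if $X$ visits $S$ between $\sigma$ and $k$. For large $x$ this changes $p_x$ by at most $c|S|r^{-4}$. After the replacement, $p_x$ becomes
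$$\mathbb E\big[g(X_\sigma,x)/g(x);\ \omega[0,\sigma]\in A\big].$$
Letting $|x|\to\infty$ and then $r\to\infty$, we obtain $\mathbb P_{\rm IIC}(A)\le c\,\mathbb P(\omega[0,\infty)\in A)^{1/3}$. By the monotone class theorem this holds for all events. $\square$

It is therefore enough to prove the theorems when $\mathcal G$ is the cluster of $0$ in $\omega[0,\infty)$, and from now on we take this as the definition of $\mathcal G$. Put $Q(M)=M^{-1}\mathbb E[|\mathcal C|\wedge M]$.

**Lemma 2.3.** *For all $x,y,z$ and $M\ge1$,*
$$\mathbb P(x\leftrightarrow y\leftrightarrow z)\le c\sum_ug(x,u)g(u,y)g(u,z),\qquad \mathbb P(0\leftrightarrow y,\ |\mathcal C|\ge M)\le c\,(g*g)(y)\,Q(M).$$

*Proof.* We may take $x=0$, and the case $y=0$ is immediate. By (2.4),
$$1_{\{z\in K_k\}}\le\sum_{i\le k}\sum_{v\in\{X_i\}^+}1_{\{v\leftrightarrow z\}},\qquad 1_{\{|K_k|\ge M\}}\le\sum_{i\le k}\sum_{v\in\{X_i\}^+}\frac{|\mathcal C(v)|\wedge M}{M}.$$
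The right sides are independent of $(\xi_i)$. Insert them in Lemma 2.1(b), and use
$$\sum_{i\le k}\mathbb P(X_i=u,\ X_k=y)=g(u)g(u,y),$$
where the sum is over both $i$ and $k$. $\square$

Estimates related to the next three lemmas appear in [CD2], [DPR2] and [Ga]. We prove the forms that we need.

**Lemma 2.4.** *For $M\ge2$, $\ \mathbb P(|\mathcal C|\ge M)\le Q(M)\le c(M^{-1}\log M)^{1/2}$.*

*Proof.* We may assume that $M$ is an integer. Let $J(x)=\sum g(x,y)$, summed over $y\in\mathcal C(x)$ with $|y-x|\le M$. Suppose that $|\mathcal C|\ge M$ and $\operatorname{cap}(\mathcal C)\le T$. By (2.2),
$$|\mathcal C|^2/T\le \mathcal I(\mathcal C)\le\sum_{x\in\mathcal C}J(x)+c_1|\mathcal C|^2M^{-4}.$$
If $T\le M^4/2c_1$, the average of $J$ over $\mathcal C$ is therefore at least $M/2T$. By translation invariance, this average and $J(0)$ have the same expectation on $\{|\mathcal C|\ge M\}$. So Lemma 2.3 and (2.1) give
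$$\mathbb P\big(|\mathcal C|\ge M,\ \operatorname{cap}(\mathcal C)\le T\big)\le\frac{2T}M\,\mathbb E\big[J(0);|\mathcal C|\ge M\big]\le c_2\frac{T\log M}{M}\,Q(M),$$
where we may take $c_2\ge c_1$. Choose $T=M/(8c_2\log M)$. By (F3),
$$\mathbb P(|\mathcal C|\ge M)\le c_3(M^{-1}\log M)^{1/2}+\tfrac18Q(M).\tag{2.5}$$

Let $a_M=\max_{k\le M}\mathbb P(|\mathcal C|\ge k)\,(k/\log(k+1))^{1/2}$. Since $Q(M)=M^{-1}\sum_{k\le M}\mathbb P(|\mathcal C|\ge k)$, we have $Q(M)\le2a_M(M^{-1}\log(M+1))^{1/2}$. Thus (2.5) yields $a_M\le c+a_M/4$, and $a_M$ is bounded. $\square$

We next turn this upper bound into a lower bound for the volume, in the spirit of [KN].

**Lemma 2.5.** *Let $\Lambda\ni0$ be a box or $\mathbb Z^d$. Let $B_k^\Lambda$ be the ball with centre $0$ and radius $k$ in the graph $\omega^\Lambda[0,k]$. For $M\ge2$,*
$$\sum_{k\ge0}\mathbb P\big(k<\sigma_\Lambda,\ |B^\Lambda_k|\le M\big)\le cM^{1/2}(\log M)^{3/2}.$$

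*Proof.* Let $F_x$ be the indicator that $x$ lies in some graph ball about $0$ with at most $M$ vertices. In $\omega^\Lambda[0,k]$ the point $X_k$ lies in $B_k^\Lambda$. So by Lemma 2.1(a), the sum is at most
$$\mathbb E\sum_x|\varphi_0^\Lambda\varphi_x^\Lambda|\,F_x(\omega^\Lambda).$$
At most $|\mathcal C|\wedge M$ points $x$ contribute, and they all lie in $\Lambda(M)$. As $L_\Lambda\le L$, each contributes at most $Z=\max_{y\in\Lambda(M)}\varphi_y^2$. For large $c'$ we have $\mathbb E[Z;Z>c'\log M]\le c/M$. The sum is therefore at most $c'MQ(M)\log M+c$, and we apply Lemma 2.4. $\square$

**Lemma 2.6.** *With probability at least $1-c(M^{-1}\log M)^{1/2}$, the cluster $\mathcal C$ lies within graph distance $M^{1/2}(\log M)^6$ of $0$, and inside $\Lambda(M^{1/4}(\log M)^3)$.*

*Proof.* We may assume that $M$ is large. Let $r_0=\lceil aM^{1/4}(\log M)^{3/4}\rceil$ and $\Lambda=\Lambda(r_0)$, and put
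$$A=\{|K^\Lambda[0,\sigma_\Lambda-1]|\le M\}.$$
Lemma 2.5 gives $\mathbb E[\sigma_\Lambda;A]\le cr_0^2/a^2$, while $\mathbb P(\sigma_\Lambda\le\delta r_0^2)\le c\delta$. So we can fix $a=a(d)$ such that $\mathbb P(A)\le\frac12$.

Let $T_i$ be the first time that $|X|=i(2r_0+2)$. The boxes $X_{T_i}+\Lambda$ are at mutual distance at least $2$, and $X$ leaves the $i$-th one by time $T_{i+1}$. If $|K_{T_j}|\le M$, then the translate of $A$ occurs in each of the first $j$ boxes. By the strong Markov property and (F1),
$$\mathbb P(|K_{T_j}|\le M)\le2^{-j}.\tag{2.6}$$
Also $\mathbb P(T_j>k)\le c\exp(-c'k/(jr_0)^2)$. Taking $j=\lceil(k/r_0^2)^{1/3}\rceil$, we obtain
$$\mathbb P(|K_k|\le M)\le c\exp\big(-c'(k/r_0^2)^{1/3}\big).\tag{2.7}$$

Let $n=M^{1/2}(\log M)^6$ and $r=M^{1/4}(\log M)^3$. Count the points of $\mathcal C$ which are at graph distance more than $n$ from $0$, or outside $\Lambda(r)$. By Lemma 2.1(b) and Hölder's inequality, the expectation of this count on $\{|\mathcal C|\le M\}$ is at most
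$$c\sum_{k>n}\mathbb P(|K_k|\le M)^{1/3}+c\sum_{k\le n}\mathbb P\big(|K_k|\le M,\ |X_k|>r\big)^{1/3}.$$
Now $n/r_0^2\ge c(\log M)^{9/2}$ and $r/r_0\ge c(\log M)^{9/4}$. So (2.7) and (2.6) bound the two sums by $c/M$. Lemma 2.4 deals with the event $|\mathcal C|>M$. $\square$

**Proposition 2.7.** *Almost surely, for all large $n$:*

*(a) $|B(0,n)|\ge cn^2(\log n)^{-6}$;*

*(b) $|K_n|\le n^2(\log n)^5$, and $K_n\subset B(0,n(\log n)^9)\cap\Lambda(n^{1/2}(\log n)^5)$;*

*(c) $|\mathcal G\cap\Lambda(n)|\le n^4(\log n)^3$, and $d_{\mathcal G}(0,\Lambda(n)^c)\le n^2(\log n)^3$.*

*Proof.* We give failure probabilities which are summable along $n=2^j$. The Borel–Cantelli lemma and monotonicity in $n$ then complete the proof.

(a) For $\Lambda=\mathbb Z^d$ and $k\le n$ we have $B_k^\Lambda\subset B(0,n)$. So Lemma 2.5 gives
$$\mathbb P(|B(0,n)|\le M)\le cn^{-1}M^{1/2}(\log M)^{3/2}.$$
For $M=n^2(\log n)^{-6}$ this is $O((\log n)^{-3/2})$.

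(b) Let $M=n^2(\log n)^4$, and condition on $X$. There are at most $cn$ points $v\in X[0,n]^+$. By Lemmas 2.4 and 2.6, outside an event of probability $cn(M^{-1}\log M)^{1/2}=O((\log n)^{-3/2})$, we have $\sum_v|\mathcal C(v)|\le M$, and each $\mathcal C(v)$ satisfies the bounds of Lemma 2.6 about $v$. Further, $X[0,n]\subset\Lambda(n^{1/2}\log n)$ except with probability $c(\log n)^{-2}$. Now use (2.4), noting that $U[0,n]\subset B(0,n+1)$.

(c) By (2.4), $\mathbb E|\mathcal G\cap\Lambda(n)|\le c\sum_{y\in\Lambda(n)}(g*g)(y)\le cn^4$. Also $d_{\mathcal G}(0,\Lambda(n)^c)\le\sigma_{\Lambda(n)}$, which has mean at most $cn^2$. Apply Markov's inequality with a factor $(\log n)^2$. $\square$

## 3. Cut times and effective resistance

**Definition 3.1.** An integer $t\ge1$ is a *cut time* if $X_s\notin K_{t-1}^+$ for all $s\ge t+2$. Let $N_n$ be the number of cut times in $[1,n]$.

**Lemma 3.2.** *We have $d_{\mathcal G}(0,K_n^c)\ge N_n/2$ and $R_{\rm eff}(0,K_n^c)\ge N_n/8d$.*

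*Proof.* For a cut time $t\le n$, let $\Pi_t$ be the set of edges of $\mathcal G$ with exactly one endpoint in $K_{t-1}$. This set separates $0$ from $K_n^c$.

An edge of $\Pi_t$ is not in $\omega[0,t-1]$, so it is incident with some $X_i$, $i\ge t$. Then $X_i\in K_{t-1}^+$, and so $i\in\{t,t+1\}$. Hence $|\Pi_t|\le4d$.

If $t'\ge t+2$ is another cut time, then $X_{t'},X_{t'+1}\notin K_{t-1}^+$, so $\Pi_t\cap\Pi_{t'}=\emptyset$. This gives at least $N_n/2$ disjoint cutsets. The Nash-Williams inequality [LP, Section 2.5] gives the resistance bound. $\square$

We now localize the definition. For $t\in\mathbb Z$ and $m\ge2$, let $K^{t,m}$ be the set of vertices connected to $X_{t-1}$ in
$$W[t-m,t-1]\ \cup\ O_{X_t+\Lambda(\sqrt m)}.$$
Let $I_t^m$ be the indicator that $X_s\notin(K^{t,m})^+$ for $t+2\le s\le t+m$. Then $I^m_t$ is decreasing in $m$, and $\rho(m)=\mathbb EI_t^m$ does not depend on $t$.

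**Lemma 3.3.** *For $m\ge2$, $\ \rho(m)\ge c/\log m$.*

*Proof.* By monotonicity we may take $m$ large. For finite $S\subset\mathbb Z^d$, let ${\rm Es}(z,S)$ be the probability that a simple random walk from $z$ avoids $S^+$ at all times $s\ge2$. The equilibrium measure of $S^+$ is carried by $S^+\setminus S$, so
$$\operatorname{cap}(S)\le\operatorname{cap}(S^+)\le2d\sum_{z\in S}{\rm Es}(z,S).\tag{3.1}$$

Let $r=m^2$ and $\Lambda=\Lambda(r)$. Let $S$ range over the nonempty intersections of the clusters of $\omega$ with $\Lambda$. By (2.2) and the Cauchy–Schwarz inequality,
$$\Big(\mathbb E\sum_S|S|^2\Big)^2\le\mathbb E\sum_S|S|\operatorname{cap}(S)\ \cdot\ \mathbb E\sum_S|S|\,\mathcal I(S).$$
By (F2), $\mathbb E\sum_S|S|^2\ge cr^{d+2}$. By Lemma 2.3 and (2.1),
$$\mathbb E\sum_S|S|\,\mathcal I(S)=\sum_{x,y,z\in\Lambda}g(y,z)\,\mathbb P(x\leftrightarrow y\leftrightarrow z)\le cr^2\sum_{y,z\in\Lambda}g(y,z)\,(g*g)(y-z)\le cr^{d+2}\log r .$$
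Combining these bounds with (3.1),
$$\frac{c\,r^{d+2}}{\log r}\le\sum_{z\in\Lambda}b(z),\qquad\text{where }\ b(z)=\sum_{x\in\Lambda}\mathbb E\big[{\rm Es}(z,\mathcal C(z)\cap\Lambda);\ z\leftrightarrow x\big].\tag{3.2}$$

We always have $b(z)\le cr^2$, and we use this for the $O(r^{d-1}m)$ points $z$ such that $z+\Lambda(m)\not\subset\Lambda$.

For any other $z$, apply Lemma 2.1(b) with $X$ started at $z$. The term $x=z$ and the terms with $k\le m$ contribute at most $cm$. If $k>m$, then $K[0,k]\cap\Lambda$ contains the set $K^*$ of vertices connected to $X_1$ in $W[1,m]\cup O_{z+\Lambda(\sqrt m)}$. The set $K^*$ is independent of $\xi_0$, of $\xi_k$, and of the steps of $X$ after time $m$. These later steps spend mean time at most $cr^2$ in $\Lambda$. Since ${\rm Es}(z,S)$ is decreasing in $S$,
$$b(z)\le cm+cr^2\,\mathbb E\,{\rm Es}(z,K^*).$$
By time reversal, $K^*-z$ has the law of $K^{0,m}$, and $K^{0,m}$ is independent of $(X_s)_{s\ge0}$. Hence $\mathbb E\,{\rm Es}(z,K^*)\le\rho(m)$.

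The right side of (3.2) is therefore at most $cr^{d+2}(\rho(m)+1/m)$, which proves the lemma. $\square$

**Proposition 3.4.** *If $2\le m\le n\le m'$, then*
$$\mathbb P\Big(N_n<\tfrac14n\rho(m)\Big)\le c\Big(\frac{m(\log m)^2}{n}+\log\frac{\rho(m)}{\rho(m')}+\frac n{m'}\Big).$$

*Proof.* Let $Z=\sum_{t=1}^nI_t^m$ and $Z'=\sum_{t=1}^nI_t^{m'}$. We show in turn that $Z$ is close to its mean, that $Z'$ is close to $Z$, and that $N_n\ge Z'$.

Let $f_t$ be the conditional expectation of $I_t^m$ given all the $(X_i,D_i)$. It is a function of $(X_{t+i}-X_t,D_{t+i})_{|i|\le m}$. So $f_t$ and $f_{t'}$ are independent if $|t-t'|>2m$. By (F1), $I^m_t$ and $I^m_{t'}$ are conditionally independent when $|X_t-X_{t'}|>2\sqrt m+2$. Hence, by (2.1),
$$\operatorname{Var}Z\le n(4m+1)+\sum_{t,t'\le n}\mathbb P\big(|X_t-X_{t'}|\le2\sqrt m+2\big)\le cnm .$$
Chebyshev's inequality and Lemma 3.3 give
$$\mathbb P\big(Z<\tfrac12n\rho(m)\big)\le cm(\log m)^2/n .\tag{3.3}$$

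Next, $Z-Z'$ is nonnegative and has mean $n(\rho(m)-\rho(m'))$. Therefore
$$\mathbb P\big(Z-Z'>\tfrac14n\rho(m)\big)\le4\Big(1-\frac{\rho(m')}{\rho(m)}\Big)\le4\log\frac{\rho(m)}{\rho(m')}.\tag{3.4}$$

It remains to prove that $\mathbb P(N_n<Z')\le cn/m'$. We may assume that $m'\ge144n$. Put $r=\sqrt{m'}$ and $\Lambda=\Lambda(r/2)$, and define the following events.

- $A_1$: $X[0,n]\not\subset\Lambda(r/4)$.
- $A_2$: $u\leftrightarrow v$ in $O$ for some $u\in X[0,n]^+$ and $v\in X[m',\infty)^+$.
- $A_3$: $u\leftrightarrow v$ in $O$ but not in $O_\Lambda$, for some $u\in X[0,n]^+$ and $v\in X[0,m']^+$.
- $A_4$: some loop visits $X[0,n]^+$ and leaves $\tilde\Lambda$.

Kolmogorov's inequality gives $\mathbb P(A_1)\le cn/m'$. Since $\mathbb Eg(X_k)=\sum_{j\ge k}\mathbb P(X_j=0)\le ck^{-2}$,
$$\mathbb P(A_2)\le c\sum_{i\le n}\sum_{s\ge m'}(s-i)^{-2}\le cn/m'.$$
Off $A_1$ we have $X[0,n]^+\subset\Lambda(r/3)$. So (2.3) gives
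$$\mathbb P\big((A_3\cup A_4)\setminus A_1\big)\le cnm'r^{-4}=cn/m'.$$

Suppose that none of the four events occurs, and that $t\in[1,n]$ is not a cut time. By (2.4) there exist $s\ge t+2$, $v\in\{X_s\}^+$ and $u\in U[0,t-1]$ with $u\leftrightarrow v$ in $O$. As $A_2$ fails, $s<m'$. As $A_3$ fails, $u\leftrightarrow v$ in $O_\Lambda$.

As $A_4$ fails, $O$ and $O_\Lambda$ agree on the cables incident with $X[0,n]$. So $u$ is connected to $X_{t-1}$ in $W[0,t-1]\cup O_\Lambda$. As $A_1$ fails, $\Lambda\subset X_t+\Lambda(r)$. It follows that $v\in K^{t,m'}$, and so $I_t^{m'}=0$.

Thus $N_n\ge Z'$ outside the four events. Together with (3.3) and (3.4) this completes the proof. $\square$

The middle term in Proposition 3.4 need not be small at every scale. However, Lemma 3.3 makes it small at enough of them.

**Theorem 3.5.** *Almost surely, $N_n\ge n\,h(n)^{-c}$ for all large $n$.*

*Proof.* For $j\ge2$ let
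$$m_j=(j!)^8,\qquad n_j=j^5m_j,\qquad\delta_j=\log\frac{\rho(m_j)}{\rho(m_{j+1})}\ge0 .$$
Proposition 3.4 gives
$$\mathbb P\big(N_{n_j}<\tfrac14n_j\rho(m_j)\big)\le cj^{-2}+c\,\delta_j.\tag{3.5}$$

The sum of the $\delta_j$ telescopes, so Lemma 3.3 gives $\sum_{j\le J}\delta_j\le c\log J$. Let $a_i$ be the sum of $\delta_j$ over $2^i\le j<2^{i+1}$. Then $\sum_{i\le k}a_i\le ck$, and summation by parts shows that $\sum_ia_i/i^2<\infty$.

For $i\ge5$, divide $[2^i,2^{i+1})$ into blocks of consecutive integers, with lengths between $i^2$ and $2i^2$. In each block choose a $j$ for which $\delta_j$ is least, and let $\mathcal J$ be the set of chosen indices. Then
$$\sum_{j\in\mathcal J}\delta_j\le\sum_ia_i/i^2<\infty .$$
By (3.5), Lemma 3.3 and the Borel–Cantelli lemma, a.s. $N_{n_j}\ge cn_j/\log n_j$ for all large $j\in\mathcal J$.

Consecutive elements $j<j'$ of $\mathcal J$ satisfy $j'-j\le c(\log j)^2$. Since $j\le\log n_j$, this gives
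$$n_{j'}/n_j\le\exp\big(c(\log j)^3\big)\le h(n_j)^c .$$
As $N_n$ is increasing in $n$, the theorem follows. $\square$

## 4. Heat kernel estimates on graphs

In this section $\Gamma$ is a fixed infinite, connected, locally finite graph with root $0$ and unit conductances. Let $\mu_x$ be the degree of $x$, and $\mu(B)=\sum_{x\in B}\mu_x$. The walk $Y$ jumps at rate $1$ to a uniformly chosen neighbour, and $q_t(x,y)=P^x(Y_t=y)/\mu_y$.

Let $\mathcal L_t$ be the time spent at $0$ up to time $t$, divided by $\mu_0$. For finite $B\ni0$, the Green kernel of $Y$ killed outside $B$ satisfies $g^\Gamma_B(0,y)\le g^\Gamma_B(0,0)=R_{\rm eff}(0,B^c)$; see [BK, Section 3]. Consequently $\mathcal L_{\tau_B}$ is exponential with mean $R_{\rm eff}(0,B^c)$, and
$$E^0\tau_B\le R_{\rm eff}(0,B^c)\,\mu(B).\tag{4.1}$$

The upper bound on the heat kernel needs only the volume of one ball.

**Theorem 4.1** ([BK, Corollary 4.2])**.** *If $A\ge1$, $\mu(B(0,r))\ge r^2/A$ and $t=r^3$, then $q_{2t}(0,0)\le2At^{-2/3}$.*

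**Definition 4.2.** A finite set $B\ni0$ is *$\lambda$-good at scale $s$* if
$$s/\lambda\le R_{\rm eff}(0,B^c)\le\lambda s\qquad\text{and}\qquad\mu(B)\le\lambda s^2 .$$

The following is a variant of [BK, Proposition 4.6].

**Proposition 4.3.** *Let $B$ be $\lambda$-good at scale $s$, and suppose that $\int_0^tq_u(0,0)\,du\le At^{1/3}$. Then:*

*(a) $E^0\tau_B\le\lambda^2s^3$;*

*(b) $P^0(\tau_B\le t)\le2(A\lambda t^{1/3}/s)^{1/2}$;*

*(c) if $s\ge16A\lambda t^{1/3}$, then $q_{2t}(0,0)\ge1/(4\lambda s^2)$.*

*Proof.* Part (a) follows from (4.1). For any $a>0$,
$$P^0(\tau_B\le t)\le P^0(\mathcal L_{\tau_B}\le a)+P^0(\mathcal L_t>a)\le\frac{a\lambda}s+\frac{At^{1/3}}a .$$
Optimizing over $a$ gives (b).

Under the hypothesis of (c), part (b) gives $P^0(Y_t\in B)\ge\frac12$. By the Cauchy–Schwarz inequality,
$$\tfrac14\le\Big(\sum_{y\in B}q_t(0,y)\mu_y\Big)^2\le\mu(B)\,q_{2t}(0,0).\qquad\square$$

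## 5. Random walk on the incipient infinite cluster

By Proposition 2.2 we may work with the graph $\mathcal G$ of Section 2. Fix a realization for which Proposition 2.7 and Theorem 3.5 hold. We use repeatedly that every fixed power of $\log r$ is eventually smaller than $h(r)$, and that $h(r^a)\le h(r)^2$ for fixed $a>0$ and large $r$.

*Proof of Theorem 1.3.* By Lemma 3.2 and Theorem 3.5, for all large $n$,
$$B(0,nh(n)^{-c})\subset K_n,\qquad R_{\rm eff}(0,K_n^c)\ge nh(n)^{-c}.\tag{5.1}$$

Take $n=\lceil rh(r)^{c'}\rceil$ with $c'$ large. Then $B(0,r)\subset K_n$, so Proposition 2.7(a) and (b) give $|B(0,r)|\approx r^2$.

Next take $n=\lfloor r(\log r)^{-9}\rfloor$. Then $K_n\subset B(0,r)$ by Proposition 2.7(b). Hence
$$rh(r)^{-c}\le R_{\rm eff}(0,K_n^c)\le R_{\rm eff}(0,B(0,r)^c)\le r+1 .$$

Finally take $n=\lfloor r^2(\log r)^{-11}\rfloor$, so that $K_n\subset\Lambda(r)$. By (5.1) and Proposition 2.7(c),
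$$r^2h(r)^{-c}\le R_{\rm eff}(0,\Lambda(r)^c)\le d_{\mathcal G}(0,\Lambda(r)^c)\le cr^2(\log r)^3 .$$
Also $\mathcal G\cap\Lambda(r)$ contains $B(0,nh(n)^{-c})$. So Proposition 2.7(a) and (c) give $|\mathcal G\cap\Lambda(r)|\approx r^4$. $\square$

The degrees in $\mathcal G$ are at most $2d$. So there is a constant $c_1$ such that, for all large $r$ and with $\lambda=h(r)^{c_1}$,
$$B(0,r)\text{ is $\lambda$-good at scale }r,\qquad\mathcal G\cap\Lambda(r)\text{ is $\lambda$-good at scale }r^2.\tag{5.2}$$

*Proof of Theorem 1.1.* The upper bound in (a) follows from Proposition 2.7(a) and Theorem 4.1. Integrating it, we have for all large $t$
$$\int_0^tq_u(0,0)\,du\le t^{1/3}(\log t)^7.\tag{5.3}$$

For the lower bound let $r=t^{1/3}h(t)^{c_1+1}$ and $\lambda=h(r)^{c_1}$. For large $t$ we have $r\le t$, and hence $r\ge16(\log t)^7\lambda t^{1/3}$. By (5.2), (5.3) and Proposition 4.3(c),
$$q_{2t}(0,0)\ge\frac1{4\lambda r^2}\ge t^{-2/3}h(t)^{-c}.$$
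This proves (a). Part (b) follows since $h(t)=t^{o(1)}$. $\square$

*Proof of Theorem 1.2.* Let $(B,s)$ be either $(B(0,r),r)$ or $(\mathcal G\cap\Lambda(r),r^2)$. Put $\lambda=h(r)^{c_1}$ and $t=s^3\lambda^{-3}h(r)^{-6}$. By (5.2), (5.3) and Proposition 4.3(a) and (b), for large $r$,
$$E^0\tau_B\le\lambda^2s^3,\qquad P^0(\tau_B\le t)\le2h(r)^{-1/2}.$$
Hence $E^0\tau_B\approx s^3$. Markov's inequality also gives $P^0(\tau_B>\lambda^2s^3h(r))\le h(r)^{-1}$.

Both probabilities are summable along $r=2^j$. By the Borel–Cantelli lemma and monotonicity in $r$, we have $P^0$-a.s.
$$\tau_{B(0,r)}\approx r^3,\qquad\tau_{\Lambda(r)}\approx r^6 .$$
Inverting these relations gives the bounds on the displacement. $\square$
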